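\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\mmse}{\mathsf{mmse}}
\newcommand{\mean}{\mathsf{mean}}
\newcommand{\Def}{\mathsf{Def}}
\newcommand{\Avg}{\mathsf{Avg}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\diag}{\mathsf{diag}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\epsilon}{\varepsilon}

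\title{Low communication algorithms:\\ Universal optimality of message passing for spiked matrix estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well a low rank signal in an $n\times n$ matrix can be estimated by \emph{low communication algorithms}. The entries are divided arbitrarily among players, each of whom holds a small constant fraction of them and has unlimited computational power, and the players exchange $o(n^2)$ bits in total. We prove, with no complexity assumption, that no such algorithm passes the fixed point at which the state evolution of Bayes approximate message passing (AMP) gets stuck. This holds for every finitely supported prior, every constant rank, and every regular noisy channel, and the channel enters only through its Fisher information. The same bound follows for every algorithm that makes $P$ passes over the entries, in any fixed order, with $B$ bits of memory and $PB=o(n^2)$. It also holds for every method based on $o(n/\log n)$ matrix-vector products of logarithmic precision; AMP was previously known to be optimal among first order methods with a constant number of iterations. In particular, the spectral thresholds for sparse PCA and the Kesten--Stigum threshold for the dense stochastic block model with any number of communities cannot be crossed without communicating $\Omega(n^2)$ bits, which for a graph is the size of the whole input.
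\end{abstract}

\section{Introduction}

Statistical physics makes a very precise prediction about the estimation of a low rank matrix from noisy entries \cite{LKZ15}. The best accuracy available to efficient algorithms should be that of Bayes approximate message passing (AMP), given by a fixed point of a finite-dimensional recursion called state evolution. This accuracy should depend on the noise only through its Fisher information. For many priors exhaustive search does strictly better \cite{KXZ16}, so the prediction gives the exact location of a statistical-to-computational gap.

Kunisky \cite{Kun24} supported this picture by showing that low coordinate degree functions (LCDF) have the same detection threshold through all sufficiently regular channels of a given Fisher information, and asked about universality for other classes of algorithms. To pass from LCDF to general algorithms one must invoke the low degree conjecture, which is now known to fail in some models \cite{HW21,BHJK25,Mao26}. The known optimality theorems for AMP are unconditional, but they prescribe the form of the competing algorithm and allow it only a constant number of steps or a constant degree.

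In this paper we prove the predicted lower bound for a class of algorithms defined only by a \emph{resource}, the number of bits moved between different parts of the input. AMP moves $n\,\mathsf{polylog}(n)$ bits. We show that doing better requires $\Omega(n^2)$ bits, however much computation is performed.

\subsection{Estimating low rank signals}

\begin{definition}[Regular channel]
A \emph{channel} is a family of probability measures $\sP_\theta\ll\sP_0$ on a standard Borel space, indexed by $\theta$ near $0\in\RR$. Write $L_\theta=d\sP_\theta/d\sP_0$. The channel is \emph{regular} if, as $\theta\to0$, the functions $(L_\theta-1)/\theta$ are bounded in $L^5(\sP_0)$ and converge in $L^2(\sP_0)$. The limit $s$ is the \emph{score}, and $F=\EE_{\sP_0}s^2$ is the \emph{Fisher information}.
\end{definition}

\noindent
Examples are the Gaussian and Bernoulli channels, natural exponential families whose generating function is finite near zero, and additive noise with a Lipschitz log-density. Regularity is preserved by any processing of the output, such as the censorship and quantization studied in \cite{Kun24}, because conditional expectation contracts $L^p$ norms.

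\begin{definition}[Spiked matrix model]
Fix a regular channel, a finite set $\Sigma\subset\RR^d$, a symmetric matrix $\Lambda\in\RR^{d\times d}$, and finitely many probability measures $\pi_c$ on $\Sigma$. Each $i\in[n]$ belongs to a known \emph{group} $c(i)$, and the fraction of indices in group $c$ tends to $\alpha_c>0$. Draw $x_i\sim\pi_{c(i)}$ independently. Then, independently for each pair $\{i,l\}$ with $i\ne l$, observe
\[
Y_{il}\sim\sP_{\theta_{il}},\qquad \theta_{il}=\frac{x_i^\top\Lambda x_l}{\sqrt n}.
\]
We write $S=\sum_c\alpha_c\,\EE_{a\sim\pi_c}aa^\top$.
\end{definition}

\noindent
One group and $d=1$ gives the spiked Wigner model. Larger $d$ gives block models, and two groups give rectangular data matrices.

\begin{definition}[State evolution]
For $K\succeq0$, let $a\sim\pi_c$, let $\omega\sim\sN(Ka,K)$ given $a$, and set $\mmse_c(K)=\EE\,\Cov(a\mid\omega)$. For $\Gamma\succeq0$, the \emph{state evolution map} is
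\[
\Phi(\Gamma)=S-\sum_c\alpha_c\,\mmse_c(F\Lambda\Gamma\Lambda).
\]
We call $\Gamma$ a \emph{barrier} if $\Phi(\Gamma)\prec\Gamma\prec S$.
\end{definition}

\noindent
The iteration $\Gamma_{t+1}=\Phi(\Gamma_t)$ describes the overlap of the iterates of Bayes AMP with the signal. Since $\Phi$ is monotone, this iteration never passes a barrier from below.

\subsection{Low communication algorithms}

\begin{definition}[Local protocol]
A \emph{$\delta$-local protocol} partitions the entries of $Y$ among any number of players, independently of the data, so that each holds at most $\delta n^2$ entries. The players write $T$ bits on a public board, one at a time. The board determines who writes next, and the bit written is any measurable function of the board, that player's entries, and random coins. The output is a unit vector $v\in\RR^n$ determined by the final board and the coins. We call $T$ the \emph{communication}.
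\end{definition}

\noindent
An LCDF is a sum of arbitrary functions of small sets of coordinates. A local protocol uses arbitrary functions of much larger sets, a constant fraction of the input, and composes them adaptively. In exchange, the sets must come from one partition. Neither class contains the other.

\subsection{Summary of contributions}

\paragraph{General theory on optimality}
The precise statements are in Section~\ref{sec:results}.

\begin{theorem}[Informal]
In every spiked matrix model, a barrier for state evolution is a barrier for all ``sufficiently local'' protocols with communication $o(n^2)$.
\end{theorem}

\paragraph{Applications}
We deduce the same bound for memory-bounded algorithms making many passes over the data, and for iterative methods running for a nearly linear number of steps. We then specialize to the spiked Wigner model, the dense stochastic block model, and the spiked covariance model. In each case the lower bound sits at the conjectured computational threshold, constant included.

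\paragraph{Limitations}
Our results concern estimation. We do not prove the corresponding statement for detection, and we do not treat sparse graphs. We also prove no time lower bound for algorithms that store the whole matrix and access it freely.

\subsection{Related work}

\paragraph{Optimality of AMP}
Celentano, Montanari, and Wu \cite{CMW20} and Montanari and Wu \cite{MW24} proved that Bayes AMP is optimal among first order methods with Lipschitz updates and a constant number of iterations. Montanari and Wein \cite{MW25} proved optimality among polynomials of constant degree, and Sohn and Wein \cite{SW25} located weak recovery thresholds for polynomials of growing degree. Simchowitz, El Alaoui, and Recht \cite{SER18} bounded the number of matrix-vector products needed to find a spherical spike, a setting with no statistical-to-computational gap.

\paragraph{Memory and communication}
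Lower bounds for inference under these constraints are well studied \cite{BGMNW16,Raz16,DS18}, and Fisher information under communication constraints is analyzed in \cite{BHO20}. Closest to us are Dudeja and Hsu \cite{DH24} on tensor PCA and Rashtchian, Woodruff, Ye, and Zhu \cite{RWYZ21} on planted clique and sparse PCA. Both use communication complexity to explain statistical-to-computational gaps, and both determine thresholds up to constant or larger factors. To our knowledge, the exact spectral threshold and the AMP fixed point have not previously been obtained from a bound on memory or communication.

\paragraph{Channel universality}
The role of the Fisher information was identified in \cite{LKZ15}. It was proved for the mutual information in \cite{KXZ16}, for spectral algorithms in \cite{PWBM18}, and for LCDF in \cite{Kun24}. The recent works \cite{HKKLMT26,CL26} derive the failure of subgraph counts and of eigenvalue tests from low degree bounds.

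\paragraph{Techniques}
Our proof is a cavity argument carried out conditionally on the board, and it borrows several tools. Pinning random coordinates is due to \cite{Mon08,RT12}. Lemma~\ref{lem:influence} follows the entropy proof of Chang's inequality \cite{IMR14}. Lemma~\ref{lem:pieces} is a decomposition in the spirit of \cite{Eld20}, built greedily like the density-restoring partitions of \cite{GPW17}. We use Marton's coupling \cite{Mar86}, and our stopping rule adapts the sparse vector technique of differential privacy \cite{DR14}.

\section{Notation}

We write $|\cdot|$ for the Euclidean norm and $\preceq$ for the semidefinite order. An event holds \emph{with high probability} if its probability tends to one, and $o_{\PP}(1)$ denotes a quantity tending to zero in probability under $\PP$. Implicit constants may depend on the model. We write $x=(x_1,\dots,x_n)\in\Sigma^n$ and $\pi$ for its law. For probability measures on $\Sigma^n$, $\mean(\nu)\in(\RR^d)^n$ is the mean of $\nu$, and $\nu'\le C\nu$ is a pointwise inequality. \emph{Row $i$} is the set of entries $\{i,l\}$ with $l\ne i$, and $Y_{-i}$ consists of all other entries.

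\section{Main results}
\label{sec:results}

\subsection{General theory}

\begin{theorem}[Optimality of state evolution]
\label{thm:main}
Let $\Gamma$ be a barrier for a spiked matrix model. There is $\delta>0$ such that, for every sequence of $\delta$-local protocols with communication $T=o(n^2)$ and every $u\in\RR^d$, the output $v$ satisfies
\begin{equation}
\label{eq:main}
\frac1n\Big(\sum_{i=1}^nv_i\la u,x_i\ra\Big)^2\le u^\top\Gamma u+o_{\PP}(1).
\end{equation}
\end{theorem}

\noindent
Equivalently, exceeding $u^\top\Gamma u$ by a constant with constant probability requires $\Omega(n^2)$ bits. The set of barriers depends on the channel only through $F$. Some bound on $\delta$ is necessary, since a player who holds all the entries can compute the Bayes estimator alone.

\begin{corollary}[Memory-bounded algorithms]
\label{cor:stream}
Suppose that an algorithm makes $P$ passes over the entries, always in the same order, which is arbitrary but independent of the data. Suppose that it keeps $B$ bits of memory between entries and that its output is a function of its final state. If $PB=o(n^2)$, then \eqref{eq:main} holds for every barrier.
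\end{corollary}

\begin{corollary}[Iterative methods]
\label{cor:query}
Suppose that an algorithm accesses $Y$ only through $o(n^2/\log n)$ adaptive queries of the form $\sum_e\phi_e(Y_e)$, where $e$ ranges over the entries and the $\phi_e$ are arbitrary integer-valued functions bounded by a fixed power of $n$. Then \eqref{eq:main} holds for every barrier.
\end{corollary}

\noindent
These queries are functions of coordinate degree one. Multiplying a vector by an entrywise transformation of $Y$, in fixed-point arithmetic with $O(\log n)$ bits, takes $n$ of them. Corollary~\ref{cor:query} therefore covers $o(n/\log n)$ steps of AMP, Krylov methods, gradient descent, or Langevin dynamics in such arithmetic, with arbitrary computation between steps.

\subsection{Applications}

In the following, a \emph{low communication algorithm} is an algorithm as in Corollary~\ref{cor:stream} or~\ref{cor:query}, or an $o(1)$-local protocol with communication $o(n^2)$.

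\paragraph{Spiked Wigner models}
Take one group, $d=1$, $\Lambda=\lambda$, and $S=1$. Let $q_*$ be the infimum of the set $\{q\in(0,1):\Phi(q)<q\}\cup\{1\}$. Unless the graph of $\Phi$ touches the diagonal without crossing it, $q_*$ is the limit of state evolution started from an infinitesimal overlap.

\begin{corollary}
\label{cor:wigner}
Every low communication algorithm has $\la v,x\ra^2/n\le q_*+o_{\PP}(1)$. If the prior is centered and $|\lambda|<1/\sqrt F$, then $q_*=0$.
\end{corollary}

\begin{remark}[Sharpness]
The following matching results are known, and we neither use nor reprove them. For Gaussian noise and $\lambda>1$, Bayes AMP with spectral initialization reaches the first positive fixed point of $\Phi$ \cite{MV21}. For a broad class of additive noise, the top eigenvector of the matrix $s(Y_{il})$ has positive overlap with $x$ once $\lambda>1/\sqrt F$ \cite[Theorem 4.8]{PWBM18}. Both methods need only $O(\log n)$ matrix-vector products. The bound $o(n^2)$ cannot be improved either. Through a Bernoulli channel, $\binom n2$ bits reveal the whole input, and for a sufficiently sparse Rademacher prior exhaustive search succeeds for some $\lambda<1/\sqrt F$ \cite{KXZ16}.
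\end{remark}

\paragraph{Stochastic block models}
Assign each of $n$ vertices to one of $q\ge2$ communities uniformly at random. Join two vertices with probability $p+(q-1)\lambda/\sqrt n$ if they lie in the same community and $p-\lambda/\sqrt n$ otherwise, where $p\in(0,1)$ is fixed. The Kesten--Stigum threshold is $\lambda^2=p(1-p)$.

\begin{corollary}
\label{cor:sbm}
If $\lambda^2<p(1-p)$, then every low communication algorithm has $\la v,z\ra^2=o_{\PP}(n)$, where $z$ is the centered indicator vector of any community.
\end{corollary}

\paragraph{Spiked covariance models}
Let $n=n_1+n_2$ with $n_c/n\to\alpha_c>0$. Let $w\in\RR^{n_1}$ and $z\in\RR^{n_2}$ be independent, each with i.i.d.\ centered, finitely supported entries of variance one. We observe $n_1$ samples in dimension $n_2$, where the $l$th coordinate of sample $i$ is drawn from $\sP_{\lambda w_iz_l/\sqrt n}$.

\begin{corollary}
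\label{cor:wishart}
If $F\lambda^2\sqrt{\alpha_1\alpha_2}<1$, then every low communication algorithm that outputs a unit vector $v\in\RR^{n_2}$ has $\la v,z\ra^2=o_{\PP}(n)$.
\end{corollary}

\noindent
For example, no learner that reads one sample at a time, stores $O(n\log n)$ bits, and trains for $o(n/\log n)$ epochs can pass the spectral threshold.

\section{Protocols and posteriors}

Fix a barrier $\Gamma$ and a sequence of $\delta$-local protocols with $1\le T=o(n^2)$. We choose $\delta$ in Section~\ref{sec:stop}. Rescaling $\Sigma$, $\Lambda$, and $\Gamma$, we assume $|a|\le1$ for all $a\in\Sigma$. Fixing the coins, we assume the protocols are deterministic.

By repeatedly merging two players who each hold at most $\delta n^2/2$ entries, and then adding idle players, we may assume there are exactly $k=\lceil1/\delta\rceil+1$ players. Let $Y^j$ be the data of player $j$, and let
\[
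N_{ij}=\{l:\text{player $j$ holds }\{i,l\}\},\qquad \sS=\{N_{ij}:i\in[n],\ j\in[k]\}\cup\{[n]\}.
\]

\subsection{Smoothing the protocol}

Set $\rho=1/\log^2n$ and $\beta=(T/n^2)^{1/4}$, so that $\beta\to0$. We first show that the data are essentially a noisy copy of other data with the same Fisher information. The next two lemmas are routine and are proved in Appendix~\ref{app:omitted}.

\begin{lemma}[Denoised channel]
\label{lem:denoise}
For large $n$, there are probability densities $\widetilde L_\theta$ with respect to $\sP_0$ such that, uniformly over the possible values $\theta$ of the $\theta_{il}$,
\[
|\log\widetilde L_\theta|\le\rho,\qquad
\|\widetilde L_\theta-1-\theta s\|_{2}=o(n^{-1/2}),\qquad
\|(1-\beta)\widetilde L_\theta+\beta-L_\theta\|_{1}=o(n^{-2}).
\]
\end{lemma}

From now on we draw $Y$ using the densities $\widetilde L_\theta$, and we drop the tilde. Before the protocol begins, each player privately replaces each entry, independently with probability $\beta$, by a fresh sample from $\sP_0$. By Lemma~\ref{lem:denoise}, this changes the joint law of $x$ and the board by $o(1)$ in total variation. The symbol $Y$ always refers to the data \emph{before} this resampling. We write $L(Y^j\mid x')$ for the product, over the entries of player $j$, of the densities corresponding to a signal $x'$.

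\begin{lemma}[Small shares]
\label{lem:share}
There is a constant $C_0$, independent of $\delta\in(0,1]$, such that with high probability $|\log L(Y^j\mid x')|\le C_0\sqrt\delta\,n$ for all $j\in[k]$ and $x'\in\Sigma^n$.
\end{lemma}

Let $\Pi_t$ be the first $t$ bits on the board. Let $f_j(p\mid Y^j)$ be the probability, over the resampling, that player $j$'s data are consistent with all of the bits assigned to that player in the string $p$. Then we have the usual rectangle property,
\begin{equation}
\label{eq:rect}
\PP[\Pi_t=p\mid x,Y]=\prod_{j=1}^kf_j(p\mid Y^j).
\end{equation}
Let $\Avg_e$ denote integration of the entry $e$ against $\sP_0$.

\begin{lemma}[Small influences]
\label{lem:influence}
Let $f=f_j(p\mid\cdot)$. At every point $y$ with $f(y)>0$,
\[
\sum_e\Big(1-\frac{\Avg_ef(y)}{f(y)}\Big)^2\le\frac1{2\beta^2}\log\frac1{f(y)}.
\]
\end{lemma}
\begin{proof}
Let $R_e$ indicate that entry $e$ is resampled. Given $R_e=1$, the probability of consistency with $p$ is $\Avg_ef(y)$. So, conditionally on consistency, $R_e$ has mean $\beta\,\Avg_ef(y)/f(y)$. The relative entropy of the conditional law of $(R_e)$ with respect to its original product law is at most $\log(1/f(y))$. It is also at least the sum of the relative entropies of the marginals. Now apply Pinsker's inequality to each marginal.
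\end{proof}

\subsection{Decomposing a posterior}

\begin{lemma}[Concentrated pieces]
\label{lem:pieces}
Let $\nu$ be a probability measure on $\Sigma^n$ and let $\kappa>0$. The support of $\nu$ can be partitioned into \emph{pieces} such that:
\begin{enumerate}
\item The pieces of mass less than $e^{-\kappa n}/n$ have total mass at most $1/n$.
\item If $x$ is drawn from $\nu$ conditioned on a piece, and $m$ is its mean, then $\EE|\la h,x-m\ra|\le|h|/\sqrt\kappa$ for all $h\in(\RR^d)^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m_A$ be the mean of $\nu$ conditioned on $A$. While the set $R$ of unassigned points is nonempty, take as the next piece a nonempty $A\subseteq R$ maximizing $|m_A|^2+\kappa^{-1}\log\nu(A)$. Since $|m_A|^2\le n$, comparison with $R$ gives $\nu(A)\ge e^{-\kappa n}\nu(R)$. This proves the first claim.

For the second, split $A$ into at most two parts $A_b$ according to whether $\la h,x-m_A\ra\ge0$, and let $p_b=\nu(A_b)/\nu(A)$. By maximality,
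\[
\sum_bp_b|m_{A_b}-m_A|^2=\sum_bp_b\big(|m_{A_b}|^2-|m_A|^2\big)\le\frac1\kappa\sum_bp_b\log\frac1{p_b}\le\frac1\kappa.
\]
Hence $\EE|\la h,x-m_A\ra|=\sum_bp_b|\la h,m_{A_b}-m_A\ra|\le|h|/\sqrt\kappa$.
\end{proof}

\subsection{Pinning}

Because $\Gamma$ is a barrier and $\mmse_c$ is continuous, we can fix $\gamma,\epsilon_0\in(0,1)$ so that the matrices
\[
K=F\Lambda(\Gamma+\gamma I)\Lambda,\qquad M_c=(1-\epsilon_0)\,\mmse_c(K)
\]
satisfy
\begin{equation}
\label{eq:slack}
\Gamma+\gamma I\preceq S,\qquad\sum_c\alpha_cM_c\succeq S-\Gamma.
\end{equation}
We use $M_c$ as a benchmark for the error in group $c$. The \emph{deficit} of an estimate $m$ measures how far its error falls below the benchmark:
\[
\Def(x,m)=\frac1n\max_{N\in\sS}\ \max_{|u|=1}\ \sum_{l\in N}\Big(u^\top M_{c(l)}u-\la u,x_l-m_l\ra^2\Big)\le1.
\]

Let $\sigma_1,\sigma_2,\dots$ be uniform in $[n]$ and independent of each other and of everything else. The first $r$ \emph{pins} are the pairs $(\sigma_1,x_{\sigma_1}),\dots,(\sigma_r,x_{\sigma_r})$. Given a random variable $U$, let $\sF_r$ be the $\sigma$-algebra generated by $U$ and the first $r$ pins.

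\begin{definition}
We call $U$ \emph{$\epsilon$-uninformative} if, for every unit vector $u$ and every sequence $r=r(n)\le\epsilon n$,
\[
\max_{N\in\sS}\sum_{l\in N}\Big(u^\top M_{c(l)}u-\Var(\la u,x_l\ra\mid\sF_r)\Big)\le o_{\PP}(n).
\]
\end{definition}

Let $N^{(c)}$ be the set of members of $N$ in group $c$ that are not among $\sigma_1,\dots,\sigma_r$. For $r\le\epsilon_0n$, Hoeffding's inequality gives, simultaneously for all $N\in\sS$,
\begin{equation}
\label{eq:unpinned}
|N^{(c)}|\ge(1-\epsilon_0)\,|\{l\in N:c(l)=c\}|-o_{\PP}(n).
\end{equation}
The covariance of $\pi_c$ dominates $\mmse_c(K)$, so a constant $U$ is $\epsilon$-uninformative for every $\epsilon\le\epsilon_0$.

The next lemma says that an uninformative variable remains useless after an exponentially large reweighting. Set $a(\eta,\epsilon)=10^{-4}\eta^2\epsilon$.

\begin{lemma}[Stability under reweighting]
\label{lem:pin}
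Let $\eta,\epsilon\in(0,1)$, let $U$ be $\epsilon$-uninformative, and let $\nu$ be a probability measure on $\Sigma^n$ determined by $U$. With high probability, every probability measure $\nu'\le e^{a(\eta,\epsilon)n}\nu$ has $\Def(x,\mean(\nu'))\le\eta$.
\end{lemma}
\begin{proof}
Write $a=a(\eta,\epsilon)$, $R=\lceil\epsilon n\rceil$, and $m^r=\EE[x\mid\sF_r]$. Fix $N\in\sS$ and a unit vector $u$. For $y\in(\RR^d)^n$, define
\[
g_{r,l}(y)=\mathbf 1\{l\in N\}\big(\la u,x_l-y_l\ra^2-\la u,m^r_l-y_l\ra^2\big).
\]
This function is \emph{affine} in $y$, and it is bounded by $4$ in absolute value on $\Sigma^n$. For fixed $y\in\Sigma^n$, the variable $X_r=g_{r,\sigma_{r+1}}(y)$ is $\sF_{r+1}$-measurable, and
\[
\EE[X_r\mid\sF_r]=\frac1n\sum_{l\in N}\Var(\la u,x_l\ra\mid\sF_r),\qquad
\EE[X_r\mid\sF_r,x]=\frac1n\sum_lg_{r,l}(y).
\]
Apply the Azuma--Hoeffding inequality for each of these two filtrations, conditionally on $U$. Except with conditional probability $2e^{-\eta^2R/2048}\le2e^{-4an}$, we get
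\begin{equation}
\label{eq:azuma}
\frac1{Rn}\sum_{r=0}^{R-1}\sum_lg_{r,l}(y)\ge\frac1{Rn}\sum_{r=0}^{R-1}\sum_{l\in N}\Var(\la u,x_l\ra\mid\sF_r)-\frac\eta4.
\end{equation}

Let $u$ range over a fixed $(\eta/40)$-net of the sphere. By Markov's inequality, with high probability the set of $y$ violating \eqref{eq:azuma} for some $N$ and $u$ has $\nu$-measure at most $e^{-2an}$. Its $\nu'$-measure is then at most $e^{-an}$. Averaging over $y\sim\nu'$ shows that \eqref{eq:azuma} holds at $y=\mean(\nu')$, up to an error $o(1)$.

The left side of \eqref{eq:azuma} is at most $\frac1n\sum_{l\in N}\la u,x_l-y_l\ra^2$. The positive part of the maximum in the definition of uninformativeness is at most $n$, so its expectation is $o(n)$ uniformly in $r<R$. The right side of \eqref{eq:azuma} is therefore at least $\frac1n\sum_{l\in N}u^\top M_{c(l)}u-\eta/4-o_{\PP}(1)$, uniformly in $N$. Passing from the net to the sphere costs at most another $\eta/4$.
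\end{proof}

\section{Optimality of state evolution: Proof of Theorem~\ref{thm:main}}

We stop the protocol when some player is about to beat the benchmark. Until then, each player is uncertain about $x$. The board says little about a typical row, so this uncertainty acts on the row as fresh Gaussian noise. It follows that $x_i$ is known no better than after one step of state evolution. Since $\Gamma$ is a barrier, no player is about to beat the benchmark after all, and the protocol is never stopped.

\subsection{The stopping rule}
\label{sec:stop}

We choose the remaining constants in the following order:
\begin{enumerate}
\item $a_0=a(\gamma/2,\epsilon_0)$, and $\delta\in(0,1)$ with $2C_0\sqrt\delta\le a_0/4$. This determines $k$.
\item $\epsilon_1\in(0,\epsilon_0]$ with $\epsilon_1\log|\Sigma|\le a_0/4$.
\item $\eta=\gamma/(8k)$, $a_1=a(\eta,\epsilon_1)$, and $\kappa=\min\{a_1\eta/2,\ a_0/4\}$.
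\end{enumerate}
Let $\bar f_j(p\mid x)=\EE[f_j(p\mid Y^j)\mid x]$, and define probability measures on $\Sigma^n$ by
\[
\nu_t^{-j}(x')\propto\pi(x')\prod_{j'\ne j}\bar f_{j'}(\Pi_t\mid x'),\qquad
\nu_t^j(x')\propto\nu_t^{-j}(x')\,L(Y^j\mid x').
\]
The first is determined by the board. By \eqref{eq:rect}, the second is the posterior of $x$ given $(\Pi_t,Y^j)$. We measure the progress of the protocol by
\[
W_t=\max_{j\in[k]}\ \sup_{\nu'}\Big\{\Def(x,\mean(\nu'))-\frac1{a_1n}\log\Big\|\frac{d\nu'}{d\nu_t^j}\Big\|_\infty\Big\},
\]
where $\nu'$ ranges over probability measures with $\nu'\ll\nu_t^j$.

The stopping time will depend on $x$ and $Y$. We randomize it so that it reveals almost nothing about any one row. Put $H=\log^{3/2}n$. Given everything else, run a Poisson process with rate $\exp(H(W_t-2\eta))$ on $[t,t+1)$, for $0\le t<T$. Let $\tau$ be the integer part of its first point, and let $\tau=T$ if there is no point. Note that the string $\Pi_\tau$ determines $\tau$. With high probability,
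\begin{equation}
\label{eq:stop}
W_t<3\eta\ \text{ for all }t<\tau,\qquad\text{and}\qquad W_\tau>\eta\ \text{ if }\tau<T.
\end{equation}
Indeed, the probability of surviving the first step with $W_t\ge3\eta$ is at most $\exp(-e^{H\eta})$, and the probability of stopping at a step with $W_t\le\eta$ is at most $Te^{-H\eta}$.

\subsection{The cavity measure}

Fix a group $c$. We add to the probability space an independent index $i$, uniform in group $c$, and we continue to write $\PP$ for the law of $(i,x,Y,\Pi_\tau,\sigma)$. Define the \emph{cavity measure} $\PP^\circ$ by making two changes:
\begin{enumerate}
\item The entries of row $i$ are drawn independently from $\sP_0$.
\item The stopping rule computes $W_t$ with $x_i$ replaced by $0$, and with the factors from row $i$ deleted from each $L(Y^j\mid x')$.
\end{enumerate}
Under $\PP^\circ$, the label $x_i$ is independent of $(i,x_{-i},Y,\Pi_\tau,\sigma)$.

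Let $s_n$ be the score truncated at $\pm n^{1/4}$ and recentered under $\sP_0$, so that $s_n\to s$ in $L^2(\sP_0)$. Define
\[
G_i=\frac1{\sqrt n}\sum_{l\ne i}s_n(Y_{il})\,\Lambda x_l,\qquad J=F\Lambda S\Lambda,\qquad\ell(a,g)=\exp\Big(\la a,g\ra-\frac12a^\top Ja\Big).
\]

\begin{lemma}[Removing a row]
\label{lem:compare}
Let $\mathcal L=\prod_{l\ne i}L_{\theta_{il}}(Y_{il})$.
\begin{enumerate}
\item $\TV(\PP,\mathcal L\cdot\PP^\circ)\to0$.
\item Under $\PP^\circ$, $G_i$ converges in law to $\sN(0,J)$, we have $\mathcal L=\ell(x_i,G_i)+o_{\PP^\circ}(1)$, and $\mathcal L$ is uniformly integrable. The measures $\PP$ and $\PP^\circ$ are mutually contiguous.
\item Let $N\in\sS\cup\{\varnothing\}$ be any function of $(x,Y,\Pi_\tau,\sigma)$, and let $r=r(n)$ be deterministic. In every subsequential limit in law under $\PP$, the variable $\mathbf 1\{i\in N^{(c)}\}$ is independent of $(x_i,G_i)$.
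\end{enumerate}
\end{lemma}
\begin{proof}
The measure $\mathcal L\cdot\PP^\circ$ differs from $\PP$ only in the stopping rule. Deleting row $i$ changes $\log\nu_t^j$ by at most $2\rho n$, and replacing $x_i$ changes any deficit by at most $4/n$. So $W_t$ changes by at most $2\rho/a_1+4/n=o(1/H)$, and all the rates change by a uniform factor $1+o(1)$. Obtain both Poisson processes by thinning one whose rate is the larger of the two. Its first point belongs to both with probability $1-o(1)$, which proves the first claim. The other two are standard consequences of the central limit theorem, proved in Appendix~\ref{app:compare}.
\end{proof}

\subsection{One step of state evolution}

Fix an \emph{observer} $j_0\in\{0,1,\dots,k\}$ and let $U=(\Pi_\tau,Y^{j_0})$. Here $Y^0$ is empty, so observer $0$ sees only the board. Fix also $r=r(n)$. Split $Y^j$ into its part $Y_i^j$ in row $i$ and the remainder $Y^j_{-i}$. For $j\in[k]$, define
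\[
C_j=\begin{cases}
(i,\Pi_\tau,Y^j_{-i},\text{first $r$ pins})&\text{if }j=j_0,\\
(i,\Pi_\tau,Y^j_{-i})&\text{if }j\ne j_0\text{ and }\tau\ge1,\\
(i,\Pi_\tau)&\text{if }j\ne j_0\text{ and }\tau=0.
\end{cases}
\]
Apply Lemma~\ref{lem:pieces} to the conditional law of $x$ given $C_j$ under $\PP^\circ$. Let $C_j^+$ consist of $C_j$ and the piece containing $x$. Let $\lambda_j$ be the conditional law of $x$ given $C_j^+$ under $\PP^\circ$, and let $m^j=\mean(\lambda_j)$. The players' combined error along row $i$ is
\[
V=\frac1n\sum_{l\ne i}\xi_l\xi_l^\top,\qquad\text{where }\xi_l=x_l-m_l^j\text{ for }l\in N_{ij}.
\]

\begin{lemma}[Cavity step]
\label{lem:cavity}
Let $\epsilon\le\epsilon_0$. Suppose that, for every group $c$ and every sequence $r\le\epsilon n$,
\begin{equation}
\label{eq:V}
V\succeq S-\Gamma-(\gamma+o_{\PP^\circ}(1))I.
\end{equation}
Then $U$ is $\epsilon$-uninformative.
\end{lemma}
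\begin{proof}
Suppose not. By \eqref{eq:unpinned}, there are a group $c$, a unit vector $u$, a sequence $r\le\epsilon n$, and $\zeta>0$ such that, along a subsequence and with probability at least $\zeta$, some $N\in\sS$ satisfies
\[
\sum_{l\in N^{(c)}}\Var(\la u,x_l\ra\mid\sF_r)\le|N^{(c)}|\,u^\top\mmse_c(K)u-\zeta n.
\]
Let $N$ be the first such set, or $\varnothing$ if there is none. Let $\chi=\mathbf 1\{i\in N^{(c)}\}$. Let $\hat z\in[-1,1]$ be $\chi$ times the value at $l=i$ of $\EE[\la u,x_l\ra\mid\sF_r]$. Then
\begin{equation}
\label{eq:toogood}
\EE\big[\chi(\la u,x_i\ra-\hat z)^2\big]\le\PP[\chi=1]\,u^\top\mmse_c(K)u-\zeta^2.
\end{equation}
We view $\chi$ and $\hat z$ as fixed functions of $i$, $U$, and the first $r$ pins, so that they are also defined under $\PP^\circ$. Both vanish when $i$ is pinned. Hence, under $\PP^\circ$, the label $x_i$ is independent of $(G_i,\chi,\hat z)$. In Steps 1--3 we work under $\PP^\circ$ unless we say otherwise.

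\medskip\noindent\emph{Step 1: The board says little about row $i$.}
Let $\sG$ be generated by $(i,x,Y_{-i},\Pi_\tau,\sigma)$. Given the board, the modified stopping rule does not look at row $i$. So \eqref{eq:rect} shows that, given $\sG$, the vectors $Y_i^1,\dots,Y_i^k$ are independent, with laws
\[
\mu_j(dy)\propto f_j(\Pi_\tau\mid y,Y^j_{-i})\,\sP_0^{\otimes N_{ij}}(dy).
\]
The measure $\mu_j$ is determined by $C_j$, since $f_j=1$ when $\tau=0$. Therefore
\begin{equation}
\label{eq:ci}
Y_i^j\text{ is independent of $x$ given $C_j$, and also given $C_j^+$.}
\end{equation}
Abbreviate $f_j=f_j(\Pi_\tau\mid Y^j)$, and let
\[
D=\frac1n\sum_{j=1}^k\sum_{l\in N_{ij}}\Big(1-\frac{\Avg_{il}f_j}{f_j}\Big)_+\in[0,1].
\]
Under $\PP$ we have $\prod_jf_j\ge\PP[\Pi_T\mid Y]$, and $\EE\log(1/\PP[\Pi_T\mid Y])\le T$. Lemma~\ref{lem:influence} and the Cauchy--Schwarz inequality give $\EE D=O(\sqrt T/(\beta n))=O(\beta)$. By contiguity, $\EE^\circ D\to0$. Finally, the $\mu_j$-expectation of the term $(j,l)$ in $D$ equals the expected total variation distance between $\sP_0$ and the $\mu_j$-conditional law of $Y_{il}$ given the other coordinates.

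\medskip\noindent\emph{Step 2: Coupling with a fresh row.}
Let $A_j$ be the vector $n^{-1/2}\sum_{l\in N_{ij}}s_n(Y_{il})\Lambda m_l^j$, rounded to the grid of mesh $1/n$. Let $Z_j=A_j$, except that $Z_{j_0}$ also records $\chi$ and the rounding of $\hat z$ to this grid. (If $j_0=0$, then $\chi$ and $\hat z$ are already $\sG$-measurable.) Each $Z_j$ is a function of $(C_j^+,Y_i^j)$ and takes $n^{O(1)}$ values.

Given $(C_j^+,Z_j)$, couple $Y_i^j$ with a vector $(Y_l^*)_{l\in N_{ij}}$ of law $\sP_0^{\otimes N_{ij}}$, one coordinate at a time. At coordinate $l$, use a maximal coupling of $\sP_0$ with the law of $Y_{il}$ given $C_j^+$, $Z_j$, and the earlier coordinates of $Y_i^j$. Do this independently for the different players.

The expected number of disagreements is the sum of the corresponding total variation distances. Removing $Z_j$ from the conditioning changes this sum by $O(\sqrt{n\log n})$, by Pinsker's inequality and the chain rule for mutual information. By convexity, conditioning next on all the other coordinates can only increase it. The expected number of disagreements is thus at most $n\,\EE^\circ D+O(\sqrt{n\log n})=o(n)$.

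Let $\Delta_l=s_n(Y_{il})-s_n(Y_l^*)$. Both $Y_{il}$ and $Y_l^*$ have marginal law $\sP_0$, under which the functions $s_n^2$ are uniformly integrable. It follows that $\EE^\circ|\Delta|^2=o(n)$. By \eqref{eq:ci}, the vector $(\Delta_l)_{l\in N_{ij}}$ is independent of $x$ given $C_j^+$. We may therefore apply Lemma~\ref{lem:pieces} for each player and each of the $d$ coordinates, which gives
\[
\EE^\circ\Big|\frac1{\sqrt n}\sum_{l\ne i}\Delta_l\xi_l\Big|\le\frac{kd\,\EE^\circ|\Delta|}{\sqrt{\kappa n}}=o(1).
\]
Writing $A=\sum_jA_j$, we conclude that
\begin{equation}
\label{eq:split}
G_i=A+B+o_{\PP^\circ}(1),\qquad B=\frac1{\sqrt n}\sum_{l\ne i}s_n(Y_l^*)\,\Lambda\xi_l.
\end{equation}

\medskip\noindent\emph{Step 3: Extracting Gaussian noise.}
Let $\sH$ be generated by $\sG$ and $Z_1,\dots,Z_k$. The variables $Y_l^*$ are i.i.d.\ and independent of $\sH$. The variables $\xi$, $V$, $A$, and $\chi$ are $\sH$-measurable, and so is $\hat z$ up to an error $1/n$. The $\xi_l$ are bounded. By Lindeberg's theorem, the conditional characteristic function of $B$ given $\sH$ differs by $o(1)$ from that of $\sN(0,F\Lambda V\Lambda)$, at each point and uniformly in $\xi$.

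Since $G_i$ and $B$ are tight, so is $A$. Pass to a subsequence along which $(x_i,G_i,A,B,V,\chi,\hat z)$ converges in law. We use the same letters for the limit, and write $\EE_\infty$ for its expectation. In the limit $G_i=A+B$, the conditional law of $B$ given $(A,V,\chi,\hat z)$ is $\sN(0,F\Lambda V\Lambda)$, and
\[
F\Lambda V\Lambda\succeq F\Lambda(S-\Gamma-\gamma I)\Lambda=J-K\succeq0
\]
by \eqref{eq:V} and \eqref{eq:slack}. The limiting law of $(G_i,\chi,\hat z)$ can therefore be realized with
\[
G_i=\omega+B_0,\qquad B_0\sim\sN(0,J-K)\text{ independent of }(\omega,\chi,\hat z).
\]

\medskip\noindent\emph{Step 4: Comparison with a Gaussian channel.}
By Lemma~\ref{lem:compare}, the limiting law of $(x_i,G_i,\chi,\hat z)$ under $\PP$ is obtained by reweighting this limit by $\ell(x_i,G_i)$. After the reweighting, $\chi$ is independent of $(x_i,G_i)$. The weight is a positive function of $(x_i,G_i)$ alone, so the same independence holds before the reweighting, and the law of $\chi$ is the same in both cases.

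In particular, $G_i\sim\sN(0,J)$ given $\chi$. Dividing characteristic functions shows that $\omega\sim\sN(0,K)$ given $\chi$. Integrating out $x_i$ and then $B_0$, we obtain
\begin{align*}
\lim\EE\big[\chi(\la u,x_i\ra-\hat z)^2\big]
&=\EE_\infty\Big[\chi\sum_a\pi_c(a)(\la u,a\ra-\hat z)^2\,e^{\la a,\omega\ra-a^\top Ka/2}\Big]\\
&\ge\EE_\infty[\chi]\cdot\mathop{\EE}_{\omega\sim\sN(0,K)}\ \min_{z\in\RR}\sum_a\pi_c(a)(\la u,a\ra-z)^2\,e^{\la a,\omega\ra-a^\top Ka/2}.
\end{align*}
The exponential is the density of $\sN(Ka,K)$ with respect to $\sN(0,K)$. The last expectation is thus $u^\top\mmse_c(K)u$, which contradicts \eqref{eq:toogood}.
\end{proof}

\subsection{The protocol is never stopped}

To verify \eqref{eq:V}, we compare the measures $\lambda_j$ with posteriors whose deficits we control.

\begin{lemma}[Domination]
\label{lem:dom}
With high probability under $\PP^\circ$, the following hold for all $j\in[k]$:
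\begin{enumerate}
\item If $j\ne j_0$ and $\tau\ge1$, then $\lambda_j\le e^{a_1\eta n}\,\nu^j_{\tau-1}$.
\item If $j\ne j_0$ and $\tau=0$, then $\lambda_j\le e^{a_1\eta n}\,\pi$.
\item If $j=j_0$ and $r\le\epsilon_1n$, then $\lambda_j\le e^{a_0n}\,\nu^{-j}_\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conditioning on an event of probability $p$ multiplies a measure by at most $1/p$. Also, for any event $E$ and $\sigma$-algebra $\mathcal A$, the probability that $E$ occurs while $\PP^\circ[E\mid\mathcal A]<p$ is at most $p$. So conditioning on whichever of $Q$ disjoint events occurs costs a factor at most $nQ$, except with probability $1/n$. This remains true if each event comes with its own $\mathcal A$.

By Lemma~\ref{lem:pieces}, with high probability passing from $C_j$ to $C_j^+$ costs at most $ne^{\kappa n}$. For each fixed $t$, the laws of $(i,x,Y,\Pi_t)$ under $\PP$ and $\PP^\circ$ have density ratio between $e^{-\rho n}$ and $e^{\rho n}$. Thus $\PP^\circ[x\in\cdot\mid i,\Pi_t,Y^j]\le e^{2\rho n}\nu_t^j$. By \eqref{eq:ci}, we may add $Y_i^j$ to $C_j$ without changing the conditional law of $x$.

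For the first claim, on the event $\tau=t$ we start from $(i,\Pi_{t-1},Y^j)$ and condition further on $\tau=t$ and on the $t$th bit. Here $Q\le2T$, so the total cost is $e^{(\kappa+o(1))n}\le e^{a_1\eta n}$. For the second claim, we start from $i$ alone and condition on $\tau=0$.

For the third claim, we start from $(i,\Pi_t,Y^j,\sigma_1,\dots,\sigma_r)$ and condition on $\tau=t$ and on the values of the pins. Here $Q\le(T+1)|\Sigma|^r$. By Lemma~\ref{lem:share} and contiguity, $\nu_\tau^j\le e^{2C_0\sqrt\delta n}\nu_\tau^{-j}$ with high probability. The total exponent is
\[
\big(\kappa+\epsilon_1\log|\Sigma|+2C_0\sqrt\delta+o(1)\big)n\le a_0n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By contiguity, $\PP$ and $\PP^\circ$ have the same events of high probability. We first claim that, for any observer $j_0$, with high probability
\begin{equation}
\label{eq:others}
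\Def(x,m^j)\le4\eta\qquad\text{for all }j\ne j_0.
\end{equation}
If $\tau\ge1$, then $W_{\tau-1}<3\eta$ by \eqref{eq:stop}. Taking $\nu'=\lambda_j$ in the definition of $W_{\tau-1}$ and using the first claim of Lemma~\ref{lem:dom} gives \eqref{eq:others}. If $\tau=0$, we use the second claim instead, together with Lemma~\ref{lem:pin} for constant $U$ and $\nu=\pi$.

The sets $N_{i1},\dots,N_{ik}$ belong to $\sS$ and partition $[n]\setminus\{i\}$. So \eqref{eq:slack} gives
\begin{equation}
\label{eq:sum}
V\succeq S-\Gamma-\Big(\sum_{j=1}^k\Def(x,m^j)+o(1)\Big)I.
\end{equation}

\emph{The board is uninformative.} Take $j_0=0$. By \eqref{eq:others}, the sum in \eqref{eq:sum} is at most $4k\eta=\gamma/2$. Lemma~\ref{lem:cavity} shows that $\Pi_\tau$ is $\epsilon_0$-uninformative.

\emph{Each player's view is uninformative.} Take $j_0\in[k]$ and $r\le\epsilon_1n$. The measure $\nu_\tau^{-j_0}$ is determined by $\Pi_\tau$. The previous paragraph, Lemma~\ref{lem:pin}, and the third claim of Lemma~\ref{lem:dom} give $\Def(x,m^{j_0})\le\gamma/2$ with high probability. With \eqref{eq:others}, the sum in \eqref{eq:sum} is at most $\gamma$. Lemma~\ref{lem:cavity} shows that $(\Pi_\tau,Y^{j_0})$ is $\epsilon_1$-uninformative.

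\emph{The stopping rule does not fire.} For each $j$, apply Lemma~\ref{lem:pin} with $U=(\Pi_\tau,Y^j)$ and $\nu=\nu_\tau^j$. With high probability, every $\nu'\le e^{a_1n}\nu_\tau^j$ has deficit at most $\eta$. Every other $\nu'$ pays a penalty greater than $1$ in the definition of $W_\tau$, while deficits are at most $1$. Thus $W_\tau\le\eta$, and \eqref{eq:stop} shows that $\tau=T$ with high probability.

\emph{Conclusion.} We may now regard the output $v$ as a function of $\Pi_\tau$. We may assume $|u|=1$. Put $z_l=\la u,x_l\ra$, and fix $h\in[-1,1]$ and $\eta'\in(0,1)$. Let $\nu$ be a product measure on $\Sigma^n$ whose mean $m$ has $\la u,m_l\ra$ equal to the point nearest to $h\sqrt n\,v_l$ in the convex hull of $\{\la u,a\ra:a\in\Sigma\}$. By Lemma~\ref{lem:pin} with $U=\Pi_\tau$ and $\nu'=\nu$, and by \eqref{eq:slack}, with high probability
\[
\frac1n|z-h\sqrt n\,v|^2\ge\frac1n\sum_l\la u,x_l-m_l\ra^2\ge u^\top(S-\Gamma)u-2\eta'.
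\]
Since $|z|^2/n\to u^\top Su$ in probability, we get $2h\la z,v\ra/\sqrt n-h^2\le u^\top\Gamma u+3\eta'$ with high probability. This holds simultaneously for all $h$ in a fixed $\eta'$-net of $[-1,1]$. Choosing $h$ nearest to $\la z,v\ra/\sqrt n$ gives $\la z,v\ra^2/n\le u^\top\Gamma u+4\eta'$. As $\eta'$ is arbitrary, \eqref{eq:main} follows.
\end{proof}

\section{Applications}

\subsection{Simulating algorithms: Proof of Corollaries~\ref{cor:stream} and~\ref{cor:query}}

Given a barrier, take $\delta$ from Theorem~\ref{thm:main}. For Corollary~\ref{cor:stream}, cut the stream into $k=O(1/\delta)$ consecutive blocks of at most $\delta n^2$ entries, one for each player. The players run the algorithm, writing its memory state on the board at the end of each block. This uses $kPB=o(n^2)$ bits.

For Corollary~\ref{cor:query}, use any such partition. To answer a query, each player writes down the partial sum over that player's entries. This uses $O(k\log n)$ bits for each query, and $o(n^2)$ bits in total. \qed

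\subsection{Spectral thresholds: Proof of Corollaries~\ref{cor:wigner}, \ref{cor:sbm}, and~\ref{cor:wishart}}

A low communication algorithm satisfies \eqref{eq:main} for every barrier. Taking barriers that decrease to $q_*$ proves the first claim of Corollary~\ref{cor:wigner}; the case $q_*=1$ is trivial. For the other claims, it suffices to find arbitrarily small barriers.

Suppose that $\pi_c$ is centered with covariance $S_c$. The posterior mean of $a$ given $\omega$ is a function of $(\omega,K)$ with bounded second derivatives, and Taylor expansion shows that it equals $S_c\omega+O(|\omega|^2+\|K\|)$. Therefore, as $\Gamma\to0$,
\begin{equation}
\label{eq:lin}
\Phi(\Gamma)=F\sum_c\alpha_c\,S_c\Lambda\Gamma\Lambda S_c+O(\|\Gamma\|^{3/2}).
\end{equation}
With one group, $S=I$, and $\Lambda=\lambda I$, this shows that $tI$ is a barrier for all small $t>0$ whenever $F\lambda^2<1$. This completes the proof of Corollary~\ref{cor:wigner}.

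For Corollary~\ref{cor:sbm}, take the uniform prior on the vertices $a_1,\dots,a_q$ of a regular simplex in $\RR^{q-1}$, scaled so that $\la a_b,a_{b'}\ra=q\mathbf 1\{b=b'\}-1$. This prior is centered and has $S=I$. Take $\Lambda=\lambda I$ and $\sP_\theta=\mathsf{Ber}(p+\theta)$, so that $F=1/(p(1-p))$. The centered indicator of community $b$ has entries $\la a_b/q,x_i\ra$, and the claim follows from \eqref{eq:main}.

For Corollary~\ref{cor:wishart}, give the first group the labels $(w_i,0)$ and the second the labels $(0,z_l)$. Let $\Lambda$ have zero diagonal and off-diagonal entries $\lambda$. The entries within a group are pure noise and can be ignored, and we pad $v$ with zeros. For $\Gamma=t\,\diag(\sqrt{\alpha_1},\sqrt{\alpha_2})$, equation \eqref{eq:lin} reads
\[
\Phi(\Gamma)=F\lambda^2\sqrt{\alpha_1\alpha_2}\;\Gamma+O(t^{3/2}).
\]
Thus $\Gamma$ is a barrier for all small $t>0$. \qed

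\appendix

\section{Omitted proofs}
\label{app:omitted}

\subsection{Denoised channel: Proof of Lemma~\ref{lem:denoise}}

Write $L_\theta-1=w_\theta+w'_\theta$, where $w_\theta=(L_\theta-1)\mathbf 1\{|L_\theta-1|\le\rho/8\}$. Since $\theta=O(n^{-1/2})$, the $L^5$ bound gives
\[
\|w'_\theta\|_1=O(\rho^{-4}n^{-5/2})=o(n^{-2}),\qquad\|w'_\theta\|_2^2=O(\rho^{-3}n^{-5/2})=o(n^{-1}).
\]
Set $\widetilde L_\theta=1+(w_\theta-\EE_{\sP_0}w_\theta)/(1-\beta)$. For large $n$ we have $|\widetilde L_\theta-1|\le\rho/2$, which gives the first claim. The other two follow from the display, since $\EE_{\sP_0}w_\theta=-\EE_{\sP_0}w'_\theta$, $\beta\to0$, and $\|L_\theta-1-\theta s\|_2=o(\theta)$. \qed

\subsection{Small shares: Proof of Lemma~\ref{lem:share}}

Fix $x$ and $x'$. Then $\log L(Y^j\mid x')$ is a sum of at most $\delta n^2$ independent terms of the form $\log L_{\theta'}(y)$, where $y$ has density $L_\theta$. Each term is bounded by $\rho$ and has second moment $O(1/n)$. Its mean is
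\[
\EE_{\sP_0}[(L_\theta-1)(L_{\theta'}-1)]+O(\|L_{\theta'}-1\|_2^2)=O(1/n).
\]
The sum thus has mean $O(\delta n)$ and variance $O(\delta n)$. Since $\rho\to0$, Bernstein's inequality shows that its absolute value exceeds $C_0\sqrt\delta\,n$ with probability at most $(2|\Sigma|)^{-n}$, for a suitable $C_0$ and all large $n$. Take a union bound over $x'$ and $j$. \qed

\subsection{Removing a row: Proof of Lemma~\ref{lem:compare}}
\label{app:compare}

It remains to prove the second and third claims. By the law of large numbers, we may restrict attention to $x$ with $\frac1n\sum_lx_lx_l^\top=S+o(1)$.

For the second claim, condition on $i$ and $x$. Lindeberg's theorem gives the limiting law of $G_i$. Under $\PP^\circ$, the variables $w_l=L_{\theta_{il}}(Y_{il})-1$ are independent, centered, and bounded by $2\rho$. By Lemma~\ref{lem:denoise} and the weak law of large numbers,
\[
\sum_lw_l=\la x_i,G_i\ra+o_{\PP^\circ}(1),\qquad\sum_lw_l^2=x_i^\top Jx_i+o_{\PP^\circ}(1).
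\]
Expanding $\log(1+w_l)$ gives the formula for $\mathcal L$. The variable $\mathcal L$ is nonnegative with mean one, and its limit in law is positive with mean one. So $\mathcal L$ is uniformly integrable, and $\mathcal L\cdot\PP^\circ$ and $\PP^\circ$ are mutually contiguous. By the first claim, so are $\PP$ and $\PP^\circ$.

For the third claim, let $\phi$ be bounded and Lipschitz. Put $\psi(a)=\EE_{g\sim\sN(Ja,J)}\phi(a,g)$ and $\bar\psi=\EE_{a\sim\pi_c}\psi(a)$. Under $\PP$ and given $x$, the vector $G_l$ has mean $Jx_l+o(1)$ and covariance $J+o(1)$. Lindeberg's theorem gives $\EE[\phi(x_l,G_l)\mid x]=\psi(x_l)+o(1)$, uniformly in $l$.

Now fix $N\in\sS$ and condition on $\sigma$. Changing one entry of $Y$ changes $\sum_{l\in N^{(c)}}\phi(x_l,G_l)$ by $O(n^{-1/4})$. By McDiarmid's inequality, this sum is within $n^{0.9}$ of its conditional mean given $x$, except with probability $\exp(-\Omega(n^{0.3}))$. Hoeffding's inequality similarly controls $\sum_{l\in N^{(c)}}\psi(x_l)$. A union bound over the $O(n)$ sets in $\sS$ gives
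\[
\max_{N\in\sS}\Big|\sum_{l\in N^{(c)}}\big(\phi(x_l,G_l)-\bar\psi\big)\Big|=o_{\PP}(n).
\]
Since $i$ is uniform in group $c$ and independent of the other variables, the random set $N$ in the statement satisfies
\[
\EE\big[\mathbf 1\{i\in N^{(c)}\}\,\phi(x_i,G_i)\big]=\PP[i\in N^{(c)}]\,\bar\psi+o(1).
\]
We also have $\EE\,\phi(x_i,G_i)\to\bar\psi$, and the claimed independence follows. \qed

\end{document}
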